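\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\Fl}{\mathscr{B}}
\newcommand{\Ex}{\mathscr{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
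\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Baff}{\mathbb{B}_{\mathrm{aff}}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\us}{\underline{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Parity}{Parity}

\title{Exotic tilting sheaves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the tilting objects in the heart of the exotic t-structure on the Springer resolution, with no restriction on the characteristic. They are vector bundles, and they form a category equivalent to that of Iwahori-constructible parity complexes on the dual affine Grassmannian. We also show that the Ext-vanishing between standard and costandard objects, which underlies the highest weight structure of the heart, persists when equivariance is forgotten. In particular, the vanishing theorem of Broer and Kumar--Lauritzen--Thomsen for dominant line bundles holds at bad primes, and the Springer resolution has a tilting generator over the integers.
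\end{abstract}

\maketitle

\section{Introduction}

\subsection{The exotic t-structure}

Let $G$ be a connected reductive group over an algebraically closed field $\F$ of characteristic $p\ge0$, and suppose that its derived subgroup is simply connected. Write $\tN$ for the cotangent bundle of the flag variety of $G$. The exotic t-structure on $\Db\Coh^{G\times\Gm}(\tN)$ was defined by Bezrukavnikov~\cite{Be} for $p=0$. Mautner and Riche~\cite{MR1} proved that its heart $\Ex$ is a graded highest weight category for every $p$.

The finer results on $\Ex$ exclude the bad primes. In~\cite[\S\S4.3--4.5]{MR1} one assumes that $p$ is good and that $\mathrm{Lie}(G)$ has a nondegenerate invariant form. It is shown there that costandard objects are then coherent sheaves, and that there are no non-equivariant higher extensions from standard to costandard objects. Achar--Rider~\cite{AR} and Mautner--Riche~\cite{MR2} identified the tilting objects with parity complexes on the dual affine Grassmannian, giving a modular form of the equivalence of~\cite{ABG}. They too work in good characteristic, as do the later papers~\cite{ACR,AHR} on parabolic and integral exotic sheaves. The hypothesis is really used: the proofs in~\cite{MR1} rest on a good filtration theorem which can fail at bad primes (Remark~\ref{rk:bad}).

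\subsection{Main result}

We show that the conclusions hold nevertheless. Let $\nabla^\lambda$ and $\cT^\lambda$ be the costandard object and the indecomposable tilting object attached to a weight $\lambda$. The notation for the affine Grassmannian is explained in \S\ref{ss:parity}.

\begin{thm}\label{thm:main}
The following statements hold in every characteristic.
\begin{enumerate}
\item The tilting objects of $\Ex$ are vector bundles, and its costandard objects are coherent sheaves.
\item If $\cF\in\Ex$ has a standard filtration and $\cG\in\Ex$ has a costandard filtration, then $\Hom_{\Db\Coh(\tN)}(\cF,\cG[n])=0$ for $n\ne0$.
\item There is an equivalence $\Psi\colon\Parity_{(I)}(\Gr,\F)\xrightarrow{\sim}\Tilt(\Ex)$ such that $\Psi\circ[1]\cong\la-1\ra\circ\Psi$ and $\Psi(\cE_\lambda)\cong\cT^\lambda$. Moreover
\[
(\cT^\lambda:\nabla^\mu\la m\ra)=\dim H^{m-\dim\Gr_\mu}(\Gr_\mu,j_\mu^!\cE_\lambda).
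\]
\end{enumerate}
\end{thm}

A highest weight category is determined by its tilting objects, so (3) identifies the category whose highest weight structure was found in~\cite{MR1}. The tilting multiplicities are the coefficients of the spherical $p$-Kazhdan--Lusztig polynomials, for all $p$. By~\cite[Proposition~3.11]{MR1} one also obtains an equivalence
\[
K^{\mathrm b}\Parity_{(I)}(\Gr,\F)\cong\Db\Coh^{G\times\Gm}(\tN).
\]

\subsection{Line bundles and tilting generators}

Two consequences can be stated without reference to exotic sheaves. We use a subscript $\Z$ for split integral forms, and write $\tg$ for the Grothendieck resolution.

\begin{thm}\label{thm:Z}
\begin{enumerate}
\item For every dominant weight $\lambda$ and every $n>0$ we have $H^n(\tN,\cO(\lambda))=0$, in any characteristic. The same holds on $\tg$, $\tN_\Z$ and $\tg_\Z$.
\item There is a $G_\Z\times\Gm$-equivariant vector bundle on $\tg_\Z$ which is a tilting generator, and whose restriction to $\tN_\Z$ is also a tilting generator.
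\end{enumerate}
\end{thm}

Here a tilting generator is a vector bundle without higher self-extensions which generates the derived category of quasi-coherent sheaves.

Part (1) is due to Broer~\cite{Br} for $p=0$ and to Kumar--Lauritzen--Thomsen~\cite{KLT} for good $p$, after partial results of Hesselink~\cite{He} and Andersen--Jantzen~\cite{AJ}. The proof in~\cite{KLT} passes through the unipotent variety by a Springer isomorphism, and to our knowledge the statement was open at bad primes. Part (2) was proved by Bezrukavnikov--Mirkovi\'c~\cite[Theorem~1.5.1]{BM} over $\Z[1/h!]$, where $h$ is the Coxeter number, using modular representations of Lie algebras.

\subsection{Relation with earlier methods}

In~\cite{MR1}, properties of tilting objects are deduced from the vanishing theorem of~\cite{KLT}. We argue in the opposite direction. The starting point is the construction of tilting objects by reflection functors, which comes from~\cite{BM,Do,MR1}. We apply these functors to a skyscraper sheaf, and use that such a sheaf is unchanged by arbitrarily large translations. This gives local freeness. (The braid group elements involved are those familiar from Wakimoto sheaves and from the alcove formalism of~\cite{BM}.) We then show that dominant tilting objects are trivial on the zero section, which reduces the vanishing theorem to the case $\lambda=0$.

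For Theorem~\ref{thm:main}(3) we follow the plan of~\cite{Do,MR2}: one compares a Kostant--Whittaker reduction, as in~\cite{BF}, with equivariant cohomology, and counts dimensions as in~\cite{So}. We avoid the Kostant section of the adjoint quotient and the universal centralizer. In their place we use a section of $\tg\to\ft^*$ which exists for all $p$, and a category of modules with a generic decomposition, in the style of~\cite{AJS,Ab}.

\subsection{Contents}

Section~\ref{sec:def} collects the results of~\cite{MR1} that we need. In Section~\ref{sec:van} we prove Theorem~\ref{thm:main}(1)--(2) and Theorem~\ref{thm:Z}. Section~\ref{sec:par} contains the proof of Theorem~\ref{thm:main}(3). Appendix~\ref{sec:app} checks the braid relations in two small characteristics.

\section{Definitions and recollections}\label{sec:def}

\subsection{Notation}

We keep the conventions of~\cite{MR1}. Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, and let $U$ be the unipotent radical of $B$. The Lie algebras of $T,B,G,U$ are $\ft,\fb,\fg,\fn$. The roots of $B$ are negative. We write $\X$, $\X^+$, $\Phi^+$, $W$ and $\preceq$ for the weights, the dominant weights, the positive roots, the Weyl group and the dominance order, and $\rho$ for the half sum of the positive roots. For a root $\alpha$, let $h_\alpha\in\ft$ be the differential of its coroot. It is nonzero, because the derived subgroup is simply connected.

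Set $\Fl=G/B$, and consider
\[
i\colon\tN=G\times^B(\fg/\fb)^*\hookrightarrow\tg=G\times^B(\fg/\fn)^*.
\]
An element $z\in\Gm$ acts on the fibers by $z^{-2}$. The line bundle attached to $\lambda\in\X$ on any of these varieties is denoted $\cO(\lambda)$. The \emph{twist} $\la1\ra$ is tensor product with the tautological character of $\Gm$; it raises internal degrees by one. Let $R=\mathrm S(\ft)=\cO(\ft^*)$, with $\ft$ in degree $2$. Then $\tN$ is the zero fiber of the flat morphism $\tg\to\ft^*$.

For coherent complexes $\cF,\cG$ we write $\Hom^n(\cF,\cG)$ for morphisms $\cF\to\cG[n]$ in the \emph{non-equivariant} derived category, and $\Hom^n_G(\cF,\cG)$ for those in the $G$-equivariant one. If $\cF,\cG$ are $G\times\Gm$-equivariant these spaces are graded, and their gradings are bounded below. We denote the graded space $\Hom^0_G$ by $\HOM$.

\begin{lem}\label{lem:nak}
For $\cF,\cG$ in $\Db\Coh^{G\times\Gm}(\tg)$ we have
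\[
\mathsf R\Hom(\mathsf Li^*\cF,\mathsf Li^*\cG)\cong\F\otimes^{\mathsf L}_R\mathsf R\Hom(\cF,\cG).
\]
If this complex is concentrated in degree $0$, then $\mathsf R\Hom(\cF,\cG)$ is a free $R$-module placed in degree $0$. The same holds for $\mathsf R\Hom_G$.
\end{lem}

\begin{proof}
The isomorphism follows from adjunction and the Koszul resolution of $i_*\cO$. Choose a basis $x_1,\dots,x_r$ of $\ft$. Let $C_0=\mathsf R\Hom(\cF,\cG)$, and let $C_k$ be the cone of $x_k$ acting on $C_{k-1}$. Suppose that $C_k$ is concentrated in degree $0$. Then $x_k$ is injective on $H^0(C_{k-1})$. For $n\neq0$ it is surjective on $H^n(C_{k-1})$, which therefore vanishes by the graded Nakayama lemma. By descending induction, $C_0$ is a module on which $x_1,\dots,x_r$ is a regular sequence, and so it is free.
\end{proof}

\subsection{Affine braid group and reflection functors}\label{ss:braid}

Let $\Waff=W\ltimes\X$, with translations $t_\lambda$ and the length function $\ell$ of~\cite[\S2.2]{MR1}. Let $\Omega$ be its subgroup of elements of length $0$. A simple reflection is \emph{finite} if it lies in $W$, and \emph{affine} otherwise. The braid group $\Baff$ contains elements $T_y$ ($y\in\Waff$) and $\theta_\lambda$ ($\lambda\in\X$), with $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$.

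Let $w_\lambda$ be the shortest element of $Wt_\lambda$, and write $\lambda\le\mu$ if $w_\lambda\le w_\mu$ in the Bruhat order. On $\X^+$ this order agrees with $\preceq$. We let $\Waff$ act on the right on $\X$ by the rule $Wt_\lambda y=Wt_{\lambda\cdot y}$. If $v\in W$ has minimal length such that $v\lambda$ is dominant, then $w_\lambda=t_{v\lambda}v$ has length $\ell(t_{v\lambda})-\ell(v)$, by~\cite[Lemmas~2.2 and~2.4]{MR1}. Hence
\begin{equation}\label{eq:deep}
T_{t_{v\lambda}v}=\theta_{v\lambda}\,(T_{v^{-1}})^{-1}.
\end{equation}
In particular $T_{t_\mu v}=\theta_\mu(T_{v^{-1}})^{-1}$ for \emph{all} $v\in W$ when $\mu$ is strictly dominant.

By~\cite[Theorem~1.6.1]{BR} and~\cite[\S\S3.3, 4.1]{MR1}, the group $\Baff$ acts on the right on the derived categories of coherent sheaves on $\tg$ and $\tN$ (see also Appendix~\ref{sec:app}). The functors are Fourier--Mukai transforms with equivariant kernels, so they act on both the equivariant and the non-equivariant categories. The two actions are intertwined by $\mathsf Li^*$, and we denote both by $b\mapsto\mathscr I_b$. We have
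\begin{equation}\label{eq:act}
\mathscr I_{\theta_\lambda}\cong(-)\otimes\cO(\lambda),\qquad\mathscr I_{T_w}(\cO)\cong\cO\la-\ell(w)\ra\quad(w\in W).
\end{equation}

For a finite simple reflection $s$, let $P_s\supset B$ be the minimal parabolic subgroup and $\fn_s$ the Lie algebra of its unipotent radical. Consider the natural morphism $\pi_s\colon\tg\to\tg_s=G\times^{P_s}(\fg/\fn_s)^*$, and set
\[
\Xi_s=\mathsf L\pi_s^*\,\mathsf R\pi_{s*}\la-1\ra.
\]
For an affine simple reflection $s$, fix $b\in\Baff$ and a finite simple reflection $t$ with $T_s=bT_tb^{-1}$, and set $\Xi_s=\mathscr I_{b^{-1}}\Xi_t\mathscr I_b$. By~\cite[\S4.2]{MR1} there are distinguished triangles
\begin{equation}\label{eq:tri}
\mathrm{id}\la1\ra\to\Xi_s\to\mathscr I_{T_s}\xrightarrow{[1]},\qquad
\mathscr I_{T_s^{-1}}\to\Xi_s\to\mathrm{id}\la-1\ra\xrightarrow{[1]}.
\end{equation}
For finite $s$, the morphism $\Xi_s\to\mathrm{id}\la-1\ra$ comes from restricting functions from $\tg\times_{\tg_s}\tg$ to the diagonal. The canonical bundles of $\tg$ and $\tg_s$ are $\cO\la2\dim\fg/\fn\ra$ and $\cO\la2\dim\fg/\fn_s\ra$. Thus $\pi_s^!\cong\mathsf L\pi_s^*\la-2\ra$, and every $\Xi_s$ is self-adjoint.

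\begin{lem}\label{lem:ext}
For any object $\cF$, any $y\in\Waff$ and any simple reflection $s$, the object $\Xi_s\mathscr I_{T_y}(\cF)$ is an extension, in some order, of $\mathscr I_{T_{ys}}(\cF)$ and $\mathscr I_{T_y}(\cF)\la\pm1\ra$. The sign is $+$ if $ys>y$ and $-$ if $ys<y$.
\end{lem}

\begin{proof}
In the first case $T_{ys}=T_yT_s$ and we use the first triangle in~\eqref{eq:tri}. In the second case $T_{ys}=T_yT_s^{-1}$ and we use the second one.
\end{proof}

\subsection{Standard, costandard and tilting objects}\label{ss:facts}

On $\tg$ we set
\[
\nabla^\lambda_{\tg}=\mathscr I_{T_{w_\lambda}}(\cO),\qquad\Delta^\lambda_{\tg}=\mathscr I_{(T_{w_\lambda^{-1}})^{-1}}(\cO).
\]
Their derived restrictions to $\tN$ are denoted $\nabla^\lambda$ and $\Delta^\lambda$. For dominant $\lambda$ we have $\nabla^\lambda=\cO(\lambda)$. If $\lambda^+$ is the dominant weight in $W\lambda$, then~\eqref{eq:deep} and~\eqref{eq:act} give, up to a twist,
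\begin{equation}\label{eq:RGamma}
H^n(\tN,\nabla^\lambda)\cong H^n(\tN,\cO(\lambda^+)),\qquad H^n(\tg,\nabla^\lambda_{\tg})\cong H^n(\tg,\cO(\lambda^+)).
\end{equation}
For $\omega\in\Omega$ we have $\mathscr I_{T_\omega}\nabla^\mu_{\tg}\cong\nabla^{\mu\cdot\omega}_{\tg}$. For a simple reflection $s$, either $w_\mu s=w_{\mu\cdot s}$, or $w_\mu s=s'w_\mu$ with $s'$ a finite simple reflection. So by Lemma~\ref{lem:ext}, the object $\Xi_s\nabla^\mu_{\tg}$ is an extension of
\begin{equation}\label{eq:rule}
\begin{cases}
\nabla^{\mu\cdot s}_{\tg}\text{ and }\nabla^\mu_{\tg}\la1\ra&\text{if }\mu\cdot s>\mu,\\
\nabla^{\mu\cdot s}_{\tg}\text{ and }\nabla^\mu_{\tg}\la-1\ra&\text{if }\mu\cdot s<\mu,\\
\nabla^\mu_{\tg}\la1\ra\text{ and }\nabla^\mu_{\tg}\la-1\ra&\text{if }\mu\cdot s=\mu.
\end{cases}
\end{equation}
For $\omega\in\Omega$ and a sequence $\us=(s_1,\dots,s_r)$ of simple reflections, the \emph{Bott--Samelson object} is
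\[
\cV(\omega,\us)=\Xi_{s_r}\cdots\Xi_{s_1}\mathscr I_{T_\omega}(\cO_{\tg}).
\]
It is an iterated extension of twists of objects $\nabla^\mu_{\tg}$. For each $\lambda$ we fix a reduced expression $w_\lambda=\omega s_1\cdots s_r$, and call the associated object $\cV_\lambda$. In it $\nabla^\lambda_{\tg}$ occurs once, untwisted, and all other labels $\mu$ satisfy $\mu<\lambda$.

The following facts are proved in~\cite{MR1} with no condition on $p$.
\begin{itemize}
\item[(E1)] The heart $\Ex$ is graded highest weight, with standard objects $\Delta^\lambda\la m\ra$ and costandard objects $\nabla^\lambda\la m\ra$. The space $\Hom^n_G(\Delta^\lambda,\nabla^\mu)$ is $\F$ if $\lambda=\mu$ and $n=0$, and is zero otherwise (\S\S2.5, 3.5).
\item[(E2)] The objects $\mathsf Li^*\cV(\omega,\us)$ are tilting. The object $\mathsf Li^*\cV_\lambda$ is the direct sum of $\cT^\lambda$ and of twists of objects $\cT^\mu$ with $\mu<\lambda$ (Corollary~4.2 and Remark~4.3).
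\item[(E3)] Tensoring with a finite-dimensional $G$-module preserves $\Ex$. As complexes of coherent sheaves, the objects of $\Ex$ lie in degrees $\ge0$ (Proposition~3.12 and Corollary~3.13).
\end{itemize}
As in any highest weight category, there is a surjection $\cT^\lambda\to\nabla^\lambda$ whose kernel has a costandard filtration. Costandard objects have finite left resolutions by tilting objects, and standard objects have finite right resolutions by tilting objects.

\section{Local freeness and cohomology vanishing}\label{sec:van}

\subsection{Tilting objects are vector bundles}

\begin{prop}\label{prop:vb}
The object $\cV(\omega,s_1,\dots,s_r)$ is a vector bundle of rank $2^r$ on $\tg$.
\end{prop}

\begin{proof}
We work in $\Db\Coh(\tg)$. Let $\cO_x$ be the skyscraper sheaf at a closed point $x$. Call $y\in\Waff$ \emph{deep} if $y=t_\mu v$ with $v\in W$ and $\mu$ strictly dominant. Tensoring with a line bundle does not change $\cO_x$. So for deep $y$, formulas~\eqref{eq:deep} and~\eqref{eq:act} give $\mathscr I_{T_y}(\cO_x)\cong\mathscr I_{T_{v^{-1}}}^{-1}(\cO_x)$, and then
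\begin{equation}\label{eq:pt}
\Hom^n(\cO,\mathscr I_{T_y}\cO_x)\cong\Hom^n(\mathscr I_{T_{v^{-1}}}\cO,\cO_x)\cong\Hom^n(\cO,\cO_x).
\end{equation}
This space is $\F$ for $n=0$, and is zero otherwise.

For any dominant $\lambda$ we have $\cO_x\cong\mathscr I_{T_{t_\lambda}}(\cO_x)$. By adjunction,
\[
\Hom^n(\cV(\omega,\us),\cO_x)\cong\Hom^n\bigl(\cO,\ \mathscr I_{T_{\omega^{-1}}}\Xi_{s_1}\cdots\Xi_{s_r}\mathscr I_{T_{t_\lambda}}(\cO_x)\bigr).
\]
By Lemma~\ref{lem:ext}, the second argument on the right is an iterated extension of $2^r$ objects $\mathscr I_{T_y}(\cO_x)$. Here $y=t_\lambda z\omega^{-1}$, and $z$ runs over the products of the subwords of $(s_r,\dots,s_1)$. If $\lambda$ is a large multiple of $2\rho$, all these elements $y$ are deep. By~\eqref{eq:pt}, the space $\Hom^n(\cV(\omega,\us),\cO_x)$ vanishes for $n\neq0$ and has dimension $2^r$ for $n=0$. Hence the minimal free resolution of $\cV(\omega,\us)$ at $x$ consists of a single term, of rank $2^r$, in degree $0$.
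\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}(1)}]
By (E2) and Proposition~\ref{prop:vb}, tilting objects are vector bundles. A costandard object has a finite left resolution by tilting objects, so as a complex of coherent sheaves it lies in degrees $\le0$. It lies in degrees $\ge0$ by (E3).
\end{proof}

\subsection{The structure sheaf}

The next lemma combines the Koszul method of~\cite{He} with Kostant's inequality for sums of distinct positive roots; compare~\cite[II.6.18]{Ja}. We give the proof to make clear that $p$ plays no role.

\begin{lem}\label{lem:O}
We have $H^n(\tN,\cO)=0$ for $n>0$.
\end{lem}

\begin{proof}
Fix a $W$-invariant scalar product. We first claim the following. If $\mu$ is in the root lattice and $|\mu+\rho|\le|\rho|$, then $H^n(\Fl,\cO(\mu))=0$ unless $\mu+\rho=w\rho$ for some $w\in W$ with $\ell(w)=n$.

We use descending induction for $\preceq$ on this finite set of weights. If $\mu$ is dominant then $\mu=0$, and the claim is known. Otherwise choose a simple root $\alpha$, with reflection $s$, such that $m=-\la\mu+\rho,\alpha^\vee\ra\ge0$. By~\cite[II.5.2]{Ja}, the derived induction of $\mu$ from $B$ to $P_s$ is concentrated in degree $1$. Its weights are $\mu+k\alpha$ for $1\le k\le m$, each occurring once. If $m=0$, all cohomology vanishes. If $1\le k<m$, then $|\mu+k\alpha+\rho|<|\rho|$, so $\cO(\mu+k\alpha)$ has no cohomology by induction. For $m>0$ we thus obtain
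\[
H^n(\Fl,\cO(\mu))\cong H^{n-1}(\Fl,\cO(\mu+m\alpha)),\qquad\mu+m\alpha+\rho=s(\mu+\rho).
\]
If this space is nonzero, then $s(\mu+\rho)=w'\rho$ with $\ell(w')=n-1$. Since $\la w'\rho,\alpha^\vee\ra=m>0$, we have $\ell(sw')=n$. This proves the claim.

Now let $\mu=-\sum_{\alpha\in A}\alpha$ with $A\subset\Phi^+$. Then $\mu+\rho=\frac12\sum_{\alpha\in\Phi^+}\pm\alpha$, with minus signs exactly on $A$. The set of such sums is $W$-stable, and all of them are $\preceq\rho$. So the dominant conjugate $\eta$ of $\mu+\rho$ satisfies $|\rho|^2-|\eta|^2=(\rho-\eta,\rho+\eta)\ge0$. Moreover, if $\mu+\rho=w\rho$, then applying $w^{-1}$ shows that $A=\Phi^+\cap w(-\Phi^+)$, so that $|A|=\ell(w)$. By the claim, $\cO(\mu)$ has cohomology at most in degree $|A|$.

It follows that the vector bundle on $\Fl$ associated with $\bigwedge^j\fb$ has no cohomology in degrees $>j$. The Koszul resolution of $\cO_{\tN}$ on $\fg^*\times\Fl$ has the pullback of this bundle in degree $-j$, and the lemma follows.
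\end{proof}

\subsection{Dominant tilting objects}

For standard $G$ and dominant $\lambda$ one has $\cT^\lambda\cong\mathsf T(\lambda)\otimes\cO$, where $\mathsf T(\lambda)$ is the indecomposable tilting $G$-module~\cite[Corollary~4.8]{MR1}. The following statement replaces this in general.

\begin{prop}\label{prop:dom}
For $\lambda\in\X^+$, the bundle $\cT^\lambda$ has a finite filtration by equivariant subbundles with subquotients of the form $V\otimes\cO\la m\ra$, where $V$ is a finite-dimensional $G$-module. In particular, $H^n(\tN,\cT^\lambda)=0$ for $n>0$.
\end{prop}

\begin{proof}
\emph{Step 1: for each finite simple reflection $s$, a twist of $\cT^\lambda$ is a direct summand of $\mathsf Li^*\Xi_s\cV_\lambda$.}
Since $\lambda$ is dominant, either $t_\lambda s<t_\lambda$ or $t_\lambda s=st_\lambda$. In both cases $y=\max(t_\lambda,t_\lambda s)$ lies in $Wt_\lambda$. If $\mu\le\lambda$, then $w_\mu s\le y$ by the lifting property of the Bruhat order. Passing to shortest coset representatives preserves this order, so $\mu\cdot s\le\lambda$. By~\eqref{eq:rule}, all costandard subquotients of the tilting object $\mathsf Li^*\Xi_s\cV_\lambda$ have labels $\le\lambda$, and the label $\lambda$ occurs. The claim follows.

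\emph{Step 2: the restriction $\cG$ of $\cT^\lambda$ to the zero section is a trivial vector bundle.}
The morphism $\pi_s$ contracts the fibers of $q_s\colon\Fl\to G/P_s$, viewed in the zero section. The vector bundle $\Xi_s\cV_\lambda$ is a derived pullback along $\pi_s$, so it is trivial on these projective lines. By Step~1 the same is true of $\cG$. Thus $\cG\cong q_s^*q_{s*}\cG$ for every finite $s$.

We conclude by a classical argument (compare~\cite{CPS}). Let $s_1\cdots s_d$ be a reduced expression of the longest element of $W$. Let $f_0\colon Y_0\to\Fl$ be the inclusion of the base point. Define $Y_k=Y_{k-1}\times_{G/P_{s_k}}\Fl$, with second projection $f_k$. Then $f_k^*\cG$ is the pullback of $f_{k-1}^*\cG$, so it is trivial by induction. The Bott--Samelson morphism $f_d$ is proper and birational. Hence $f_{d*}\cO=\cO$, and $\cG\cong f_{d*}f_d^*\cG$ is trivial.

\emph{Step 3.} Let $\cF\ne0$ be any $G\times\Gm$-equivariant vector bundle on $\tN$ which is trivial on the zero section. Then $\cF|_\Fl\cong\bigoplus_mV_m\otimes\cO_\Fl\la m\ra$ equivariantly, for some $G$-modules $V_m$. View $\cF$ as a graded module over the symmetric algebra of the tangent bundle of $\Fl$, and let $m$ be its lowest degree. Its component of degree $m$ is $V_m\otimes\cO_\Fl$. We obtain a morphism $V_m\otimes\cO\la m\ra\to\cF$ which is injective on the fibers at points of the zero section. The locus where it is not injective on fibers is closed and $\Gm$-stable, and therefore empty. So the cokernel is again a vector bundle which is trivial on the zero section. Induction on the rank gives the filtration.

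The last assertion now follows from Lemma~\ref{lem:O}.
\end{proof}

\subsection{Vanishing theorems}

\begin{thm}\label{thm:van}
For $\lambda\in\X^+$ and $n>0$ we have $H^n(\tN,\cO(\lambda))=0$ and $H^n(\tg,\cO(\lambda))=0$.
\end{thm}

\begin{proof}
On $\tN$ we use descending induction on $n$, for all $\lambda$ simultaneously. The statement is clear for $n>\dim\Fl$. Let $n>0$, and assume it for $n+1$. By~\eqref{eq:RGamma}, the functor $H^{n+1}(\tN,-)$ then kills every object with a costandard filtration. Consider the exact sequence
\[
0\to\cK\to\cT^\lambda\to\nabla^\lambda=\cO(\lambda)\to0
\]
in $\Ex$, where $\cK$ has a costandard filtration. In the exact sequence
\[
H^n(\tN,\cT^\lambda)\to H^n(\tN,\cO(\lambda))\to H^{n+1}(\tN,\cK),
\]
the first term vanishes by Proposition~\ref{prop:dom} and the last by induction. This settles the case of $\tN$. The case of $\tg$ follows from Lemma~\ref{lem:nak}.
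\end{proof}

\begin{cor}\label{cor:BS}
For $n>0$, the spaces $\Hom^n(\cV(\omega,\us),\nabla^\mu_{\tg})$ and $\Hom^n(\mathsf Li^*\cV(\omega,\us),\nabla^\mu)$ vanish.
\end{cor}

\begin{proof}
By adjunction the first space is $H^n(\tg,\mathscr I_{T_{\omega^{-1}}}\Xi_{s_1}\cdots\Xi_{s_r}\nabla^\mu_{\tg})$. It vanishes by~\eqref{eq:rule}, \eqref{eq:RGamma} and Theorem~\ref{thm:van}. The second assertion follows from Lemma~\ref{lem:nak}, because $\F\otimes^{\mathsf L}_R(-)$ preserves complexes in degrees $\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}(2)}]
Let $n>0$. By (E2) and Corollary~\ref{cor:BS}, we have $\Hom^n(\cT,\cG)=0$ for every tilting object $\cT$. A standard object is an iterated extension of objects $\cT[-k]$ with $\cT$ tilting and $k\ge0$. Hence $\Hom^n(\cF,\cG)=0$.

Let $n<0$. Write the regular module $\F[G]$ as an increasing union of finite-dimensional submodules $M_k$. By~\cite[Proposition~A.6]{MR1} and~\cite[Lemmas~I.4.7 and~I.4.17]{Ja} we have
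\[
\Hom^n(\cF,\cG)\cong\varinjlim_k\Hom^n_G(\cF,M_k\otimes\cG),
\]
as in the proof of~\cite[Proposition~4.15]{MR1}. Each term vanishes, since $\cF$ and $M_k\otimes\cG$ lie in $\Ex$ by (E3).
\end{proof}

\begin{remark}\label{rk:bad}
The formula $\cT^\lambda\cong\mathsf T(\lambda)\otimes\cO$ does not extend to all $p$. Let $G=\mathrm{Sp}_4$ and $p=2$. Let $M=\mathrm{Ind}_B^G(\fg/\fb)$ be the degree $2$ part of $\Gamma(\tN,\cO)$. By Lemma~\ref{lem:O} its character is the Weyl character of the highest root $\beta$. If $M$ had a good filtration, it would be $\mathrm{Ind}_B^G(\beta)$, and all its nonzero submodules would have the weight $\beta$. But the short root spaces generate a $G$-submodule of $\fg$ without this weight, and this submodule has nonzero image in $M$. So $M$ has no good filtration. Hence $\mathrm{Ext}^n_G(\mathsf T(\lambda),M)\ne0$ for some $\lambda$ and some $n>0$, and for this $\lambda$ the object $\mathsf T(\lambda)\otimes\cO$ is not tilting.
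\end{remark}

\subsection{Integral forms}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Z}}]
Let $\cF$ be a $\Gm$-equivariant vector bundle on $\tg_\Z$ or $\tN_\Z$. Each graded piece of $\mathsf R\Gamma(\cF)$ is a perfect complex of abelian groups whose formation commutes with base change. So $\cF$ has no higher cohomology as soon as this is true over every $\F$. Together with Theorem~\ref{thm:van}, this proves (1).

The kernels defining $\mathscr I_{T_s^{\pm1}}$ for finite $s$ have forms which are flat over $\Z$, by~\cite[\S1.5]{BR}. The morphisms $\pi_s$ and the line bundles $\cO(\lambda)$ are also defined over $\Z$. Write the braid group elements in the definition of $\cV_\mu$ as words in the $T_s^{\pm1}$ ($s$ finite) and the $\theta_\lambda$. We obtain an equivariant complex $\cV_{\mu,\Z}$ on $\tg_\Z$ whose derived base change to any $\F$ is $\cV_\mu$. (No relation between the functors is needed over $\Z$.) By Proposition~\ref{prop:vb}, its derived fibers at closed points lie in degree $0$, so it is a vector bundle. Let $d=\dim\Fl$, and set
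\[
\cV_\Z=\bigoplus_{\mu\le2d\rho}\cV_{\mu,\Z}.
\]
Over any $\F$, this bundle and its restriction to $\tN$ have no higher self-extensions, by Corollary~\ref{cor:BS}. By the first paragraph, the same holds over $\Z$.

It remains to prove generation. Over $\F$, induction on $\mu$ shows that the triangulated category generated by the summands $\cV_\mu$ contains $\nabla^\mu_{\tg}$ for all $\mu\le2d\rho$. In particular it contains $\cO(2k\rho)$ for $0\le k\le d$. The line bundle $\cO(2\rho)$ on $\Fl$ is ample and globally generated, so it is the pullback of $\cO(1)$ under a finite morphism $\Fl\to\mathbb P^d$. The composite $\tg\to\mathbb P^d$ is affine, and $\cO,\dots,\cO(d)$ generate the derived category of $\mathbb P^d$. Hence $\cV_\Z$ generates over $\F$.

Now suppose that $\mathsf R\Hom(\cV_\Z,\cF)=0$ for a quasi-coherent complex $\cF$ on $\tg_\Z$. Then $\F\otimes^{\mathsf L}_\Z\cF=0$ for every algebraically closed field $\F$, and so $\cF=0$. The restriction of $\cV_\Z$ to $\tN_\Z$ also generates, since $i$ is affine.
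\end{proof}

\section{Tilting objects and parity complexes}\label{sec:par}

\subsection{Reminder on parity complexes}\label{ss:parity}

Let $\check G\supset\check T$ be the complex Langlands dual group and torus, and let $\Gr=\check G(\mathbb C((z)))/\check G(\mathbb C[[z]])$. Let $I$ be the Iwahori subgroup attached to the Borel subgroup of $\check G$ whose roots are the coroots of $B$. Let $x_\lambda\in\Gr$ be the class of $z^{-\lambda}$, and let $j_\lambda\colon\Gr_\lambda\hookrightarrow\Gr$ be its $I$-orbit. (This orbit has label $-\lambda$ in~\cite{MR2}.) Then $y^{-1}x_\lambda=x_{\lambda\cdot y}$ for $y\in\Waff$, the orbit $\Gr_\lambda$ is an affine space of dimension $\ell(w_\lambda)$, and the closure order is $\le$.

Sheaves have coefficients in $\F$, so that $H^\bullet_I(\mathrm{pt})=H^\bullet_{\check T}(\mathrm{pt})=R$. We denote by $\Parity_{(I)}(\Gr,\F)$ the category of parity complexes for the stratification by $I$-orbits. Its indecomposable objects are the shifts of the parity sheaves $\cE_\lambda$, where $\cE_\lambda$ is supported on $\overline{\Gr_\lambda}$ and restricts to $\F[\ell(w_\lambda)]$ on $\Gr_\lambda$.

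For a simple reflection $s$, let $I_s\supset I$ be the minimal parahoric subgroup and $a\colon I_s\times^I\Gr\to\Gr$ the action map. The functor
\[
\Upsilon_s(\cP)=a_*(\F\,\widetilde\boxtimes\,\cP)[1]
\]
on $\Db_I(\Gr)$ is self-adjoint. For $\omega\in\Omega$ let $\delta_\omega$ be the skyscraper sheaf at the $I$-fixed point $x_{0\cdot\omega}$, and set
\[
\cP(\omega,\us)=\Upsilon_{s_r}\cdots\Upsilon_{s_1}(\delta_\omega).
\]
In $\Db_I(\Gr)$ we write $\HOM(\cP,\cP')=\bigoplus_n\Hom(\cP,\cP'[n])$. The following facts hold for any field of coefficients~\cite[\S\S2, 4.1]{JMW}.
\begin{itemize}
\item[(P1)] Each $\cP(\omega,\us)$ is an even or an odd complex. In particular it is an iterated extension of objects $j_{\mu*}\F[n]$, with all $n$ of the same parity.
\item[(P2)] For two such complexes, $\HOM(\cP,\cP')$ is free over $R$, and $\F\otimes_R\HOM(\cP,\cP')$ is the graded space of non-equivariant morphisms.
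\item[(P3)] If $\omega s_1\cdots s_r$ is a reduced expression of $w_\lambda$, then $\cP(\omega,\us)$ is the direct sum of $\cE_\lambda$ and of shifts of objects $\cE_\mu$ with $\mu<\lambda$.
\end{itemize}

\subsection{A category of modules}

Let $Q$ be the fraction field of $R$. An object of the category $\mathsf C$ is a graded free $R$-module $M$ of finite rank, together with a decomposition of $Q$-vector spaces
\[
Q\otimes_RM=\bigoplus_{\lambda\in\X}M_Q^\lambda.
\]
The graded space $\HOM(M,N)$ is spanned by the homogeneous $R$-linear maps which respect the decompositions. Its graded pieces are finite-dimensional. We regard $R$ as an object with $R_Q^0=Q$.

For $y\in\Waff$ with image $\bar y\in W$, let $M\cdot y$ be the graded space $M$, on which $f\in R$ now acts as $\bar y(f)$, with $(M\cdot y)_Q^{\lambda\cdot y}=M_Q^\lambda$. This defines a right action of $\Waff$. For a simple reflection $s$ with image $s_\alpha$ in $W$, put $h_s=h_\alpha$ (the sign will not matter), and set
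\[
\Theta'_sM=\{(m,m')\in M\oplus M\cdot s\mid m-m'\in h_sM\},\qquad\Theta_sM=\Theta'_sM\la-1\ra.
\]
Since $s_\alpha(f)\equiv f\bmod h_s$, this is an $R$-submodule. It is an extension of $M\cdot s$ by $h_sM$, hence free, and it inherits a decomposition from $M\oplus M\cdot s$. If $s$ and $t$ are simple reflections with $s=yty^{-1}$, the definitions give
\begin{equation}\label{eq:conj}
(\Theta_t(M\cdot y))\cdot y^{-1}=\Theta_sM.
\end{equation}

\begin{lem}\label{lem:adj}
The graded vector spaces $\HOM(\Theta_sM,N)$ and $\HOM(M,\Theta_sN)$ are isomorphic.
\end{lem}

\begin{proof}
Write $h=h_s$. Over $Q$, a map $\chi\colon\Theta'_sM\to N$ which respects the decompositions can be written uniquely as
\[
\chi(m,m')=h^{-1}\bigl(\phi_1(m)-\phi_2(m')\bigr),
\]
where $\phi=(\phi_1,\phi_2)$ is a map $M\to N\oplus N\cdot s$ over $Q$ which respects the decompositions. The group $\Theta'_sM$ is generated by the elements $(hm,0)$ and $(m,m)$. Hence $\chi$ takes $\Theta'_sM$ into $N$ if and only if $\phi_1(m)\in N$ and $\phi_1(m)-\phi_2(m)\in hN$ for all $m\in M$. This says exactly that $\phi(M)\subset\Theta'_sN$. The bijection $\chi\mapsto\phi$ raises degrees by $2$, which is compensated by the twists.
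\end{proof}

We set $M(\omega,\us)=\Theta_{s_r}\cdots\Theta_{s_1}(R\cdot\omega)$.

\subsection{The coherent side}

Choose root vectors $e_\alpha$ with $[e_\alpha,e_{-\alpha}]=h_\alpha$, and let $u_\alpha$ be the corresponding root subgroups. Extend elements of $\ft^*$ by zero on the root spaces. Let $\psi\in\fg^*$ take the value $1$ on $e_\alpha$ for simple $\alpha$, and vanish on $\ft$ and on the other root spaces. Consider
\[
\sigma\colon\ft^*\to\tg,\qquad\xi\mapsto[1,\psi+\xi].
\]
This morphism is $\Gm$-equivariant if $z$ acts on $\ft^*$ by $z^{-2}$ and on $\tg$ by $(2\rho^\vee(z)^{-1},z)\in G\times\Gm$. Here $2\rho^\vee$ is the sum of the positive coroots.

If no $h_\alpha$ vanishes at $\xi$, then $u\mapsto u\cdot\xi$ is an isomorphism $U\to\xi+(\fg/\fb)^*$. This follows by induction on the height of roots from the formula $(u_{-\alpha}(c)\cdot\xi)(e_\alpha)=\pm c\,\xi(h_\alpha)$. Since all $h_\alpha$ are nonzero, $G\cdot\sigma(\ft^*)$ is dense in $\tg$. Moreover the stabilizer $S\subset G_Q$ of the generic point of $\sigma$ is a $U(Q)$-conjugate of $T_Q$. We identify $S$ with $T_Q$ by the projection $B\to T$.

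Let $\mathsf D$ be the class of objects $\cF$ of $\Db\Coh^{G\times\Gm}(\tg)$ such that $\mathsf L\sigma^*\cF$ is a free $R$-module in degree $0$. It is closed under extensions. For $\cF\in\mathsf D$, the module $\kappa(\cF)=\mathsf L\sigma^*\cF$, with the decomposition given by the weight spaces of $S$, is an object of $\mathsf C$.

\begin{lem}\label{lem:kappa}
The class $\mathsf D$ is stable under the functors $\mathscr I_b$ and $\Xi_s$. There is a homomorphism $d\colon\Baff\to\Z$ such that, for $\cF\in\mathsf D$,
\[
\kappa(\mathscr I_b\cF)\cong(\kappa(\cF)\cdot y)\la d(b)\ra,\qquad\kappa(\Xi_s\cF)\cong\Theta_s\kappa(\cF),
\]
where $y$ is the image of $b$ in $\Waff$.
\end{lem}

\begin{proof}
For $b=\theta_\lambda$, note that $\kappa(\cO(\lambda))$ is free of rank one with label $\lambda$.

Let $s=s_\alpha$ be finite, and put $h=h_\alpha$. We compute the base change $C$ of $\pi_s$ along $\pi_s\sigma$. The variety $\tg$ is a divisor in the $\mathbb P^1$-bundle $\tg_s\times_{G/P_s}\Fl$. Accordingly, $C$ is defined in $\ft^*\times P_s/B$ by the equation $(\psi+\xi)(\mathrm{Ad}(g)e_{-\alpha})=0$ in $(\xi,gB)$. This equation has no solution with $gB=sB$. For $g=u_\alpha(c)$ we have $\mathrm{Ad}(g)e_{-\alpha}=e_{-\alpha}+ch-c^2e_\alpha$. Therefore
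\[
C=\mathrm{Spec}\ R[c]/(c(c-h)),
\]
where $c$ has degree $2$. As $C$ is again a divisor, the base change is Tor-independent.

On $C$ we have $u_\alpha(c)^{-1}\cdot(\psi+\xi)=\psi+\xi-c\,d\alpha$. Indeed, both sides vanish on $\fn$ and agree with $\psi$ on the positive root spaces, and $\mathrm{Ad}(u_\alpha(c))H=H-c\,d\alpha(H)e_\alpha$ for $H\in\ft$. So the projection $C\to\tg$ is
\[
(\xi,c)\mapsto u_\alpha(c)\cdot\sigma(q(\xi,c)),\qquad q(\xi,c)=\xi-c\,d\alpha.
\]
By base change and $G$-equivariance we obtain, for \emph{any} equivariant complex $\cF$,
\begin{equation}\label{eq:C}
\mathsf L\sigma^*\Xi_s\cF\cong\cO(C)\otimes_{q^*,R}\mathsf L\sigma^*\cF\,\la-1\ra.
\end{equation}
The involution $(\xi,c)\mapsto(q(\xi,c),-c)$ of $C$ exchanges $q$ and the first projection. Thus $\cO(C)$ has the basis $1,c$ for both $R$-module structures. On the component $\{c=0\}$ the map $q$ is the identity, and on $\{c=h\}$ it is $s$.

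Suppose that $\cF\in\mathsf D$, and let $M=\kappa(\cF)$. Restriction to the two components embeds $\cO(C)\otimes_{q^*,R}M$ in $M\oplus M\cdot s$. It sends $1\otimes m$ to $(m,m)$ and $c\otimes m$ to $(0,-hm)$, so its image is $\Theta'_sM$. This embedding respects the decompositions. Indeed, $S$ fixes both generic points of $C$. The corresponding Borel subgroups, $B$ and $u_\alpha(h)Bu_\alpha(h)^{-1}$, contain $S$ and are in relative position $s$. Hence the two identifications of $S$ with $T_Q$ that they provide differ by $s$. This proves the formula for $\Xi_s$ when $s$ is finite.

Under~\eqref{eq:C}, the morphism $\Xi_s\cF\to\cF\la-1\ra$ becomes restriction to $\{c=0\}$. The kernel of this restriction is $c\,\cO(C)\cong\cO(\{c=h\})\la2\ra$. By~\eqref{eq:tri}, we have $\mathsf L\sigma^*\mathscr I_{T_s^{-1}}\cF\cong s^*\mathsf L\sigma^*\cF\la1\ra$ for any $\cF$. So $\cF\in\mathsf D$ if and only if $\mathscr I_{T_s^{-1}}\cF\in\mathsf D$, and in that case $\kappa(\mathscr I_{T_s^{-1}}\cF)\cong(\kappa(\cF)\cdot s)\la1\ra$. This proves the first formula for $T_s^{\pm1}$, and hence for all $b$. The integer $d(b)$ is determined by the case $\cF=\cO$, so it is additive in $b$. Finally, the formula for $\Xi_s$ with $s$ affine follows from~\eqref{eq:conj}.
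\end{proof}

\begin{prop}\label{prop:coh}
We have $\kappa(\cV(\omega,\us))\cong M(\omega,\us)\la d(T_\omega)\ra$. For any two Bott--Samelson objects $\cV,\cV'$, the map $\HOM(\cV,\cV')\to\HOM(\kappa\cV,\kappa\cV')$ is bijective.
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:kappa}. The map is injective, because $\cV,\cV'$ are equivariant vector bundles and $G\cdot\sigma(\ft^*)$ is dense. If $\cV$ and $\cV'$ are attached to different elements of $\Omega$, their labels lie in different cosets of the root lattice, and the target is zero. So assume that both are attached to $\omega$.

It suffices to show that the source and the target have the same graded dimension. The functors $\Xi_s$ are self-adjoint, and Lemma~\ref{lem:adj} gives the same property for $\Theta_s$. We are thus reduced to the case $\cV=\mathscr I_{T_\omega}(\cO)$. With $\mu_0=0\cdot\omega$, this object is $\Delta^{\mu_0}_{\tg}=\nabla^{\mu_0}_{\tg}$.

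We show that $\HOM(\cV,\cF)\to\HOM(\kappa\cV,\kappa\cF)$ is bijective whenever $\cF$ is an iterated extension of twists of objects $\nabla^\mu_{\tg}$. By (E1) and Lemma~\ref{lem:nak}, the space $\Hom^n_G(\cV,\nabla^\mu_{\tg})$ is $R\cdot\mathrm{id}$ if $n=0$ and $\mu=\mu_0$, and is zero otherwise. By Lemma~\ref{lem:kappa}, the module $\kappa(\nabla^\mu_{\tg})$ is free of rank one with label $\mu$. So the claim holds for $\cF=\nabla^\mu_{\tg}$.

For a distinguished triangle of such iterated extensions, $\HOM(\cV,-)$ gives a short exact sequence, and $\HOM(\kappa\cV,\kappa(-))$ gives a left exact sequence. If the comparison map is bijective for the two outer terms, a diagram chase shows that it is bijective for the middle term. This completes the proof.
\end{proof}

\subsection{The constructible side}

For $\cP$ in $\Db_I(\Gr)$, let $\HH(\cP)=H^\bullet_{\check T}(\Gr,\cP)$. The weights of $\check T$ on the cells $\Gr_\lambda$ are roots of $\check G$. Their images in $R$ are the elements $h_\alpha$, which are nonzero. So the localization theorem applies with coefficients in $\F$ (see~\cite{FW}), and gives
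\[
Q\otimes_R\HH(\cP)\cong\bigoplus_\lambda Q\otimes_RH^\bullet_{\check T}(\{x_\lambda\},\cP).
\]
If $\cP$ is an iterated extension as in (P1), then $\HH(\cP)$ is free, and so it is an object of $\mathsf C$.

\begin{prop}\label{prop:top}
We have $\HH(\cP(\omega,\us))\cong M(\omega,\us)$. For any two such complexes $\cP,\cP'$, the map $\HOM(\cP,\cP')\to\HOM(\HH\cP,\HH\cP')$ is bijective.
\end{prop}

\begin{proof}
Clearly $\HH(\delta_\omega)\cong R\cdot\omega$. Let $\cP$ be an even or odd complex, and let $M=\HH(\cP)$. The direct image of $\cP$ in $\Db_I(\mathrm{pt})$ has cohomology in a single parity. It is therefore the constant complex attached to a graded vector space $V$, and $M=R\otimes V$. The direct image of $\F\,\widetilde\boxtimes\,\cP$ on $I_s/I\cong\mathbb P^1$ is then also constant, whence
\[
\HH(\Upsilon_s\cP)\cong H^\bullet_{\check T}(\mathbb P^1)\otimes V\la-1\ra.
\]
Restrict to the fibers over the two fixed points of $\mathbb P^1$. The first fiber is $\Gr$. The second is $\Gr$ with the action of $\check T$ twisted by $s$, and $a$ sends its point $x_\lambda$ to $x_{\lambda\cdot s}$. We obtain a map $H^\bullet_{\check T}(\mathbb P^1)\otimes V\to M\oplus M\cdot s$ which respects the decompositions and sends $1\otimes v$ to $(v,v)$. Now $H^\bullet_{\check T}(\mathbb P^1)$ has an $R$-basis whose restrictions to the fixed points are $(1,1)$ and $(h_s,0)$. So the map is injective with image $\Theta'_sM$. Thus $\HH(\Upsilon_s\cP)\cong\Theta_s\HH(\cP)$, which proves the first assertion.

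Let $k$ be the inclusion of the $\check T$-fixed points. We have $k^!\mathsf R\mathscr Hom(\cP,\cP')\cong\mathsf R\mathscr Hom(k^*\cP,k^!\cP')$. The localization theorem therefore shows that $\HH$ induces an isomorphism
\[
Q\otimes_R\HOM(\cP,\cP')\cong\bigoplus_\lambda\Hom_Q\bigl(\HH(\cP)^\lambda_Q,\HH(\cP')^\lambda_Q\bigr).
\]
Since $\HOM(\cP,\cP')$ is free by (P2), our map is injective.

As in the proof of Proposition~\ref{prop:coh}, adjunction now reduces us to the case $\cP=\delta_\omega$. The module $\HOM(\delta_\omega,j_{\mu*}\F)$ is $R$ if $\mu=0\cdot\omega$, and is zero otherwise. The module $\HH(j_{\mu*}\F)$ is free of rank one with label $\mu$. So the map is bijective for $\cP'=j_{\mu*}\F$. For the extensions in (P1), the long exact sequences for $\HOM(\delta_\omega,-)$ and for $\HH$ break into short exact sequences by parity. The same diagram chase finishes the proof.
\end{proof}

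\subsection{Proof of Theorem~\ref{thm:main}(3)}

Consider the two graded $R$-linear categories whose objects are the $\cP(\omega,\us)$ and the $\cV(\omega,\us)$ respectively, with morphism spaces $\HOM$. By Propositions~\ref{prop:coh} and~\ref{prop:top} they are isomorphic. (The twist $d(T_\omega)$ is harmless, as there are no morphisms between objects attached to different $\omega$.)

Apply $\F\otimes_R(-)$ to the morphism spaces. On the constructible side we obtain the non-equivariant morphisms, by (P2). On the coherent side we obtain the morphisms between the objects $\mathsf Li^*\cV(\omega,\us)$, by (E1), (E2) and Lemma~\ref{lem:nak}. Now adjoin shifts, direct sums and direct summands. By (P3) and (E2) we get an equivalence
\[
\Psi\colon\Parity_{(I)}(\Gr,\F)\xrightarrow{\sim}\Tilt(\Ex)
\]
such that $\Psi\circ[1]\cong\la-1\ra\circ\Psi$ and $\Psi(\cP(\omega,\us))\cong\mathsf Li^*\cV(\omega,\us)$. Comparing the decompositions in (P3) and (E2), we find by induction on $\lambda$ that $\Psi(\cE_\lambda)\cong\cT^\lambda$.

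It remains to compute the multiplicities. In the free $\Z[\mathsf v^{\pm1}]$-module with basis $(\mathbf m_\mu)_{\mu\in\X}$, set
\begin{align*}
\mathrm{ch}(\cT)&=\sum_{\mu,m}(\cT:\nabla^\mu\la m\ra)\,\mathsf v^m\mathbf m_\mu,\\
\mathrm{ch}(\cP)&=\sum_{\mu,m}\dim H^{m-\ell(w_\mu)}(\Gr_\mu,j_\mu^!\cP)\,\mathsf v^m\mathbf m_\mu.
\end{align*}
By~\eqref{eq:rule}, applying $\Xi_s$ to a Bott--Samelson object changes the character of its restriction to $\tN$ by the operator
\[
\mathbf m_\mu\mapsto
\begin{cases}
\mathbf m_{\mu\cdot s}+\mathsf v\,\mathbf m_\mu&\text{if }\mu\cdot s>\mu,\\
\mathbf m_{\mu\cdot s}+\mathsf v^{-1}\mathbf m_\mu&\text{if }\mu\cdot s<\mu,\\
(\mathsf v+\mathsf v^{-1})\,\mathbf m_\mu&\text{if }\mu\cdot s=\mu.
\end{cases}
\]
The same operator describes $\Upsilon_s$. By (P1) and parity, it is enough to check this on $j_{\mu*}\F[\ell(w_\mu)]$. In the first two cases, $\Upsilon_s$ sends this object to the $*$-extension of $\F[\ell(w_\mu)+1]$ from the smooth variety $\Gr_\mu\cup\Gr_{\mu\cdot s}$, in which the smaller orbit is a divisor. In the third case, $\Upsilon_s$ tensors it with $H^\bullet(\mathbb P^1)[1]$. In each case the character is as stated.

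Hence $\mathrm{ch}(\cP)=\mathrm{ch}(\Psi\cP)$ for $\cP=\cP(\omega,\us)$. By (P3) and induction on $\lambda$, we conclude that $\mathrm{ch}(\cE_\lambda)=\mathrm{ch}(\cT^\lambda)$.\qed

\appendix

\section{The braid relations in small characteristic}\label{sec:app}

The action of \S\ref{ss:braid} is quoted in~\cite{MR1} without any condition on $p$. However, the arXiv version of~\cite[Theorem~1.6.1]{BR} excludes factors of type $\mathbf F_4$ when $p=2$, and of type $\mathbf G_2$ when $p=3$. Since we want these cases too, we verify the relations here, by testing on line bundles as in~\cite{BR}.

\subsection{Relations involving one reflection}

Let $s$ be a finite simple reflection. Let $Z_s$ be the component of $\tg\times_{\tg_s}\tg$ other than the diagonal, so that $\mathscr I_{T_s}$ has kernel $\cO_{Z_s}\la-1\ra$. Let $L$ be the Levi factor of $P_s$, with Lie algebra $\mathfrak l$. Restriction of linear forms gives a smooth morphism $\tg_s\to[\mathfrak l^*/L]$. The schemes $\tg$, $\tN$, $Z_s$ and the line bundles $\cO(\lambda)$ arise from their analogues for $L$ by base change along this morphism.

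Consequently, the statements which involve only $s$ follow by flat base change from those for $L$, which is not an excluded group; see also the direct computations in~\cite{Ri}. These statements are the invertibility of $\mathscr I_{T_s}$, its compatibility with $\mathsf Li^*$, its relations with the $\mathscr I_{\theta_\lambda}$, the triangles~\eqref{eq:tri}, and the formulas for its action on line bundles. No other property of the functors is used in~\cite[\S3.1]{MR1}. By Proposition~3.3 and Corollary~3.4 there, we obtain the following fact on $\tN$. For $\lambda\in\X^+$ and any reduced expression $w=s_r\cdots s_1$ in $W$, the object $\mathscr I_{T_{s_r}}^{-1}\cdots\mathscr I_{T_{s_1}}^{-1}\cO(\lambda)$ is a twist of the costandard object with label $w\lambda$. (In that subsection costandard objects are defined by mutation, independently of the braid group.)

\subsection{Finite braid relations}

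Take two reduced expressions of the same $w\in W$. Let $F$ be the composite on $\tg$ of the functors $\mathscr I_{T_s}^{-1}$ along the first expression, followed by the inverse of the corresponding composite for the second. Let $\cK$ be the kernel of $F$. We must show that $\cK$ is the structure sheaf of the diagonal.

By the preceding fact, $\mathsf Li^*F(\cO(\lambda))$ is a line bundle for each dominant $\lambda$. Since $\Gm$ contracts $\tg$ into $\tN$, the object $F(\cO(\lambda))$ is a line bundle too. Let $\cK_x$ be the derived restriction of $\cK$ to $\tg\times\{x\}$, for a closed point $x$. It has proper support, and $\mathsf R\Gamma(\cK_x\otimes\cO(\lambda))$ is one-dimensional and in degree $0$ for all dominant $\lambda$. Taking for $\lambda$ large multiples of $2\rho$, we see that $\cK_x$ is a sheaf with Hilbert polynomial $1$, that is, the structure sheaf of a point.

Hence $\cK$ is a sheaf, flat over the second factor, and it is a line bundle on the graph of a morphism $f\colon\tg\to\tg$. Over the dense open subset of $\ft^*$ where no $h_\alpha$ vanishes, $\tg$ is the product of this subset with $G/T$. There $W$ acts, and $Z_s$ is the graph of $s$. So $f$ is the identity on a dense open subset, and therefore everywhere. Finally, the line bundle in question is $F(\cO)\cong\cO$. This proves the relation on $\tg$. The relation on $\tN$ follows by restricting the kernels.

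\end{document}
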